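# Resolutions of Ricci-flat Orbifolds with Arbitrarily Large Second Betti Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 6$ we construct closed manifolds with diameter bounded above, volume bounded below, Ricci curvature tending to zero and second Betti number tending to infinity. This disproves the bound on $b^2$ proposed by Cheeger and Naber. We also show that the local form of the bound fails for Ricci-flat metrics with holonomy contained in $\mathrm{Spin}(7)$. Both constructions resolve the quotient of a Calabi–Yau hypersurface by a symmetry whose fixed set has many components.

## 1. Introduction

The first compact manifolds with holonomy $\mathrm{Spin}(7)$ were obtained by Joyce [14, 15], by resolving quotients of tori and of Calabi–Yau 4-orbifolds. Clancy [9] applied the second method to hypersurfaces in weighted projective spaces. He observed that $b^2$ of the resolution depends on the real structure of the hypersurface, and that one family gives every value from $0$ to $9$. It is not known whether $b^2$ is bounded among compact $\mathrm{Spin}(7)$-manifolds.

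The metrics obtained by resolving a fixed orbifold have bounded diameter and do not collapse. Under these conditions one might expect the Ricci curvature alone to control the topology. Cheeger and Naber [6] proved that in dimension 4 there are then only finitely many diffeomorphism types. In higher dimensions they point to Calabi–Yau examples of Hein and Naber with unbounded $b^3$, and they propose that a bound on $b^2$ should survive [6, §9].

**Question 1.1** (Cheeger–Naber). Is there a constant $C(n,v,D)$ such that $b^2(M)\le C$ for every closed $n$-manifold with $|\mathrm{Ric}|\le n-1$, $\operatorname{diam}M\le D$ and $\operatorname{vol}M\ge v$?

Examples of Perelman [21] and Menguy [20] show that a lower Ricci bound would not be enough. We will show that a two-sided bound is not enough either, however small it is.

**Theorem 1.2.** *For each $n\ge6$ there are constants $D,v>0$ and closed connected Riemannian $n$-manifolds $M_1,M_2,\dots$ with*
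$$|\mathrm{Ric}(M_j)|\le 1/j,\qquad \operatorname{diam}M_j\le D,\qquad \operatorname{vol}M_j\ge v,\qquad b^2(M_j)\ge j .$$

Locally, the same thing happens for exact solutions of the $\mathrm{Spin}(7)$ equations.

**Theorem 1.3.** *There are a constant $v>0$ and incomplete Ricci-flat $8$-manifolds $M_j$ with holonomy contained in $\mathrm{Spin}(7)$, with points $p_j\in M_j$, such that:*

1. *the ball $B_1(p_j)$ has compact closure and volume at least $v$;*
2. *the image of $H_2(B_{1/j}(p_j),\mathbb R)$ in $H_2(M_j,\mathbb R)$ has dimension at least $j$.*

Both proofs begin with Calabi–Yau metrics on smoothings of $xy+z^m=w^k$ that are close to the flat orbifold $\mathbb C\times\mathbb C^2/\mathbb Z_m$, with $k$ large. This picture is due to Hein and Naber. The model potential we use also appears in work of Li [17], Conlon and Rochon [11] and Székelyhidi [24].

For Theorem 1.2 we insert such pieces into a closed manifold, with both orientations of the $w$-plane. We then divide by $\mathbb Z_3$ and resolve the fixed points in a different complex structure. Resolutions in a different complex structure were used by Joyce [15, Ch. 15] and by Brendle and Kapouleas [5].

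For Theorem 1.3 we divide by an antiholomorphic involution and, as in [9], control $b^2$ through the choice of real hypersurface.

## 2. Review of Ricci-flat geometry

When we write $O(r^k)$ for a tensor, we include the bounds $|\nabla^j(\cdot)|\le C_jr^{k-j}$ on its derivatives. We put $dd^c=\frac i2\partial\bar\partial$.

### 2.1. Ricci curvature and orbifold points

Let $\mathrm{Ric}'_g$ be the linearisation of the Ricci tensor. For a small symmetric tensor $k$ we have
$$|\mathrm{Ric}(g+k)-\mathrm{Ric}(g)-\mathrm{Ric}'_g(k)|\le C\big(|k||\nabla^2k|+|\nabla k|^2+|\mathrm{Rm}||k|^2\big).\tag{2.1}$$
Let $P=\nabla^*\nabla-2\mathring R$, and let $\beta k=\delta k+\frac12d\operatorname{tr}k$ be the Bianchi operator. If $g$ is Ricci-flat, then by [2, Ch. 1]
$$\mathrm{Ric}'_g(k)=\tfrac12Pk-\delta^*\beta k,\qquad \beta P=\nabla^*\nabla\beta.\tag{2.2}$$

**Lemma 2.1.** *Let $p$ be an isolated orbifold point, modelled on $\mathbb R^n/\Gamma$, near which the metric is Ricci-flat, and let $\epsilon>0$. The metric can be changed inside $B_\epsilon(p)$, by at most $\epsilon$ in $C^0$, so that it is flat near $p$ and has $|\mathrm{Ric}|\le\epsilon$ wherever it has been changed.*

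*If a Ricci-flat ALE manifold is asymptotic to $\mathbb R^n/\Gamma$, it can then be glued in at $p$, keeping $|\mathrm{Ric}|\le\epsilon$, in a region of diameter and volume at most $\epsilon$.*

*Proof.* In normal coordinates $g=g_E+k$ with $k=O(|x|^2)$, and $\mathrm{Ric}'_{g_E}(k)=O(|x|^2)$ by (2.1). For small $s$, let $\chi$ be a fixed function of $\log|x|/\log s$ which is $0$ for $|x|\le s^2$ and $1$ for $|x|\ge s$. Then $|\nabla^j\chi|\le C|x|^{-j}/|\log s|$ for $j\ge1$, so
$$|\mathrm{Ric}(g_E+\chi k)|\le C(s^2+1/|\log s|).$$
Now fix $s$. As an ALE metric is scaled down, it converges smoothly to the flat metric on a fixed annulus inside $|x|\le s^2$, and we cut off there. ∎

**Example 2.2.** Up to conjugacy in $\mathrm O(2n)$, there is only one free orthogonal action of $\mathbb Z_3$ on $S^{2n-1}$. Hence Lemma 2.1 resolves every isolated $\mathbb Z_3$-point in dimension 4 by the $A_2$ gravitational instanton. It resolves every isolated $\mathbb Z_3$-point in dimension 6 by Calabi's metric on $\mathcal O(-3)\to\mathbb{CP}^2$ (see [15, Ch. 7–8]). This includes points of type $\frac13(1,2,1)$, which have no crepant resolution in their own complex structure.

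### 2.2. The Monge–Ampère equation

We will use two results. The first concerns a smoothly bounded strictly pseudoconvex domain in a Stein manifold. There the Dirichlet problem for $(dd^cu)^n$, with smooth positive right-hand side and smooth boundary values, has a unique smooth strictly plurisubharmonic solution [12].

The second is Savin's small perturbation theorem [23], in the following form. It is used in a similar way in [8].

**Proposition 2.3.** *Let $\omega$ be a Kähler form on the unit ball in $\mathbb C^n$. There are $c,C>0$, depending only on bounds for $\omega^{-1}$ and for $\omega$ and its derivatives, with the following property. Suppose $u$ is smooth, $\omega+dd^cu>0$ and $(\omega+dd^cu)^n=e^h\omega^n$. If $\|u\|_{C^0}+\|h\|_{C^3}\le c$, then*
$$\|u\|_{C^4(B_{1/2})}\le C(\|u\|_{C^0}+\|h\|_{C^3}).$$

Indeed, the implicit function theorem reduces to the case $h=0$, Savin's theorem makes $u$ small in $C^{2,\alpha}$, and Schauder theory gives the linear estimate.

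### 2.3. $\mathrm{Spin}(7)$-structures

The following facts can be found in [14] and [15, Ch. 10]. The Cayley form on $\mathbb R^4\oplus\mathbb R^4$ is
$$\Omega_0=\mathrm{vol}_1+\mathrm{vol}_2+\sum_{a=1}^3\gamma_a\wedge\omega_a,\tag{2.3}$$
where $(\gamma_a)$ and $(\omega_a)$ are suitably oriented orthogonal bases, of length $\sqrt2$, for the self-dual forms on the two factors. Its stabiliser is $\mathrm{Spin}(7)$, and any Cayley 4-plane can be moved to the first factor by this group.

A *$\mathrm{Spin}(7)$-structure* is a 4-form $\Omega$ pointwise equivalent to $\Omega_0$. If $d\Omega=0$ we call it *torsion-free* and speak of a *$\mathrm{Spin}(7)$-manifold*. The induced metric is then Ricci-flat, with holonomy contained in $\mathrm{Spin}(7)$. A Calabi–Yau 4-fold is an example, with $\Omega=\frac12\omega^2+\operatorname{Re}\theta$.

There is a smooth equivariant retraction $\Theta$ from a neighbourhood of the orbit of $\Omega_0$ onto the orbit. Anti-self-dual 4-forms are tangent to the orbit. So there is a smooth equivariant map $\mathcal R$, vanishing to second order at $0$, such that $\Omega+\eta+\mathcal R(\eta)$ is a $\mathrm{Spin}(7)$-structure for every small anti-self-dual $\eta$.

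## 3. Calabi–Yau metrics on hypersurfaces

### 3.1. The fibre

Fix $m\ge3$. Write $Z=(x,y,z)\in\mathbb C^3$ and $f(Z)=xy+z^m$, and let $\mathbb C^*$ act by
$$\lambda\cdot Z=(\lambda^mx,\lambda^my,\lambda^2z).$$
The cone $f=0$ is $\mathbb C^2/\mathbb Z_m$, and the action on it is induced by scalar multiplication.

Let $\mathcal G_0=\mathrm U(1)\times\mathbb Z_m$ act by $(e^{it}x,e^{-it}y,\mu z)$, where $\mu^m=1$. Let $\mathcal G$ be generated by $\mathcal G_0$, the exchange of $x$ and $y$, and complex conjugation. We extend the radius of the flat cone to a $\mathcal G$-invariant function $r$, smooth and positive on $\mathbb C^3\setminus0$, with $r(\lambda\cdot Z)=|\lambda|r(Z)$.

The Stein surface $F=\{f=1\}$ is asymptotic to the cone with error $O(r^{-2m})$. By [10, Thm. 2.1] there is a unique strictly plurisubharmonic function
$$\varphi=r^2+O(r^{-2})$$
on $F$ such that $dd^c\varphi$ is Calabi–Yau for the volume form $dx\wedge dz/mx$. We call the metric $g_F$. It is hyperkähler and ALE of order 4, and $\varphi$ is $\mathcal G$-invariant by uniqueness.

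Define a vector field $V$ and a symmetric endomorphism $e$ by
$$V=\tfrac12\nabla\varphi,\qquad \nabla V=1+e .$$
Since $\varphi$ is a Kähler potential, $e$ anticommutes with the complex structure $J$. Thus $e$ and $Je$ are symmetric and trace-free. They are also divergence-free, because $g_F$ is Ricci-flat and $\Delta\varphi$ is constant. Moreover
$$V=r\partial_r+O(r^{-3}),\qquad e=O(r^{-4}),\qquad \varphi-|V|^2=O(r^{-2}).$$
We have $e\ne0$, since $F$ is not flat.

### 3.2. The model

**Definition 3.1.** Let $B$ be a flat surface and $\lambda:B\to\mathbb C^*$ a smooth function. We identify $B\times F$ with $\{f(Z)=\lambda^{2m}\}\subset B\times\mathbb C^3$ by $Z=\lambda\cdot\zeta$, where $\zeta\in F$. On this manifold we define
$$G=g_B+|\lambda|^2\,\big|d\zeta+V\,d\log|\lambda|+JV\,d\arg\lambda\big|^2_{g_F}.\tag{3.1}$$

On the total space $r$ will mean $r(Z)=|\lambda|\,r(\zeta)$, so that $|\lambda|\le Cr$. We will take $\lambda=\ell\lambda_0$, with $\lambda_0$ fixed and $\ell\to0$. Constants may depend on $\lambda_0$ but not on $\ell$.

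Over a compact subset of $B$, and for bounded $r$, the metric $G$ has bounded geometry at the scale $r$. Since $V$ and $JV$ are asymptotic to the generators of the $\mathbb C^*$-action, $G$ converges smoothly on $\{r>0\}$ to the flat metric on $B\times\mathbb C^2/\mathbb Z_m$.

Now let $\lambda_0(w)$ be holomorphic near the closed unit disc and vanish only at $w=0$. The hypersurface
$$X_\ell=\{f(Z)=\lambda(w)^{2m}\}\subset\mathbb C^4$$
is singular only at the origin. We write $d\mu$ for the volume form determined by $dx\wedge dz\wedge dw/mx$, scaled so that it equals $(dd^c(|w|^2+r^2))^3$ when $\ell=0$.

On $X_\ell$ put $u_0=|w|^2+|\lambda|^2\varphi(\zeta)$ and $\omega_0=dd^cu_0$. Completing the square shows that the metric of $\omega_0$ is $G+\kappa|dw|^2$, and that
$$\omega_0^3=(1+\kappa)\,d\mu,\qquad \kappa=|\lambda'|^2(\varphi-|V|^2).\tag{3.2}$$
We have $|\kappa|\le C\ell^2|\lambda|^2r^{-2}$, and therefore
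$$|\kappa|\le C\ell^2\qquad\text{and}\qquad|\kappa|\le C\ell^{7/2}r^{-3/2}.\tag{3.3}$$

On compact subsets of $\{r>0\}$, the $j$th derivatives of $u_0-|w|^2-r^2=|\lambda|^2(\varphi-r^2)(\zeta)$ are bounded by $C|\lambda|^4|w|^{-j}$. Hence $u_0$ extends across $w=0$ to a continuous function on $X_\ell$ which is $C^2$ away from the origin. For small $\ell$ it is strictly plurisubharmonic there, by (3.2).

### 3.3. Smoothings

**Definition 3.2.** A *smoothing* of $X_\ell$ is a sequence of nonsingular hypersurfaces $X^\nu=\{xy+q_\nu(z,w)=0\}$. Here $q_\nu$ is monic of degree $m$ in $z$, with holomorphic coefficients converging uniformly to those of $z^m-\lambda(w)^{2m}$.

Let $\Gamma\subset\mathcal G\times\mathrm O(2)$ be a compact group of holomorphic or antiholomorphic maps preserving every $X^\nu$. Away from the origin, $X^\nu$ converges smoothly to $X_\ell$. We compare tensors on the two by nearest-point projection, which is $\Gamma$-equivariant.

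**Proposition 3.3.** *For each small $\ell$ choose a smoothing, and let $\nu=\nu(\ell)$ be sufficiently large. Then $X=X^\nu\cap\{|Z|^2+|w|^2<\frac14\}$ has a $\Gamma$-invariant Calabi–Yau metric $g$ with the following properties as $\ell\to0$.*

1. *On compact subsets of $\{r>0\}$, $g$ converges smoothly to the flat metric on $\mathbb C\times\mathbb C^2/\mathbb Z_m$.*
2. *For each $s>0$, on $\{|w|\ge s\}$ we have $|\nabla^j(g-G)|\le C_s\ell^{1/2}r^{1-j}$ for $j=0,1,2$.*
3. *For small $s$, the set $\{r\le s\}$ has volume at most $Cs^4|\log s|$.*

*Proof.* Choose $R\in(\frac34,1)$ so that the Euclidean sphere of radius $R$ is transverse to $X_\ell$. Choose a smooth $\Gamma$-invariant function $b$ on $\mathbb C^4$ with $|b-u_0|\le\ell^4$ on the part of $X_\ell$ in the unit ball. On the part of $X^\nu$ in the ball of radius $R$, solve
$$(dd^cu)^3=d\mu,\qquad u=b\ \text{on the boundary}.$$
The solution is $\Gamma$-invariant by uniqueness. We take $g$ to be the metric of $dd^cu$.

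*Step 1: $u$ is bounded independently of $\nu$.* The upper bound is the maximum principle. For the lower bound, let $z_1(w),\dots,z_m(w)$ be the roots of $q_\nu$ and let $\mathcal D(w)\not\equiv0$ be its discriminant. Consider the uniformly bounded function
$$U=|w|^2+\sum_i|z-z_i(w)|+\big(|x|^{2/m}+|y|^{2/m}\big).$$
Where $xy\mathcal D\ne0$, its three terms are smooth and plurisubharmonic.

Use the coordinates $(w,z,\log x)$. By the arithmetic–geometric mean inequality, the second term has complex Hessian at least $c|q_\nu|^{-1/m}$ in the $z$-direction. The third has complex Hessian at least $c|q_\nu|^{1/m}$ in the $\log x$-direction. Taking the wedge product of the three terms gives $(dd^cU)^3\ge c\,d\mu$.

So for a large fixed $A$ and any $\epsilon>0$, the function $u-AU-\epsilon\log|xy\mathcal D|$ has no interior minimum. Letting $\epsilon\to0$ gives the lower bound.

*Step 2: barriers.* Give $\lambda$ weight 1, and let $h_i$ run over the monomials in $x,y,z,\lambda$ of weight $2m$. On $X_\ell$ the function $S=\sum|h_i|^2$ is comparable to $r^{4m}$.

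Along the fibres of $w$ we also have $\sum|\nabla h_i|^2\ge cr^{4m-2}$. By homogeneity it is enough to check this on $F$. On compact sets it follows from the monomials $\lambda^mx,\lambda^my,\lambda^{2m-2}z$. At infinity it follows from the radial derivatives of $x^2,y^2,z^m$.

For $0<\alpha<1$, the Cauchy–Schwarz inequality gives $dd^cS^\alpha\ge\alpha^2S^{\alpha-1}dd^cS$. Thus $\psi=S^{1/8m}$ is bounded and plurisubharmonic, and
$$\operatorname{tr}_{\omega_0}dd^c\psi\ge c\,r^{-3/2}.$$
Put $u_\pm=u_0\mp A\ell^{7/2}\psi$. By (3.3), for a large fixed $A$ we have on $X_\ell\setminus0$
$$dd^cu_->0,\qquad (dd^cu_-)^3>d\mu,\qquad \operatorname{tr}_{\omega_0}dd^cu_+<3\,(d\mu/\omega_0^3)^{1/3}.\tag{3.4}$$

*Step 3: comparison.* The function $L=\ell^4\log\big((|Z|^2+|w|^2)/R^2\big)$ is plurisubharmonic and vanishes on the outer boundary. By Step 1 we can choose a small sphere, depending on $\ell$ but not on $\nu$, on which $-L>\sup|u|+\sup|u_\pm|+1$.

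Consider the compact part of $X_\ell$ between the two spheres. Extend $u_0$ and $\psi$ to $C^2$ functions near it, and restrict them to $X^\nu$. For large $\nu$ the strict inequalities (3.4) persist.

The first two inequalities prevent $u-u_--L$ from having an interior minimum. At an interior maximum of $u+L-u_+$ we would have $dd^cu_+\ge dd^cu$, which contradicts the third by the arithmetic–geometric mean inequality. Inspecting the boundary values, we obtain
$$|u-u_0|\le C\ell^{7/2}+|L|.\tag{3.5}$$
Outside any fixed neighbourhood of the origin, the right-hand side is at most $C\ell^{7/2}$.

*Step 4: conclusion.* On compact subsets of $\{r>0\}$, (3.5) shows that $u\to|w|^2+r^2$ uniformly. Proposition 2.3 and elliptic regularity give (1).

Around a point with $|w|\ge s$, rescale a ball of radius $cr$ to unit size. The form $\omega_0$ then has uniformly bounded geometry in holomorphic coordinates. The rescaled difference of potentials is at most $C\ell^{7/2}r^{-2}$, and $\kappa=O(\ell^4r^{-2})$. Both are small, since $r\ge c\ell$. Proposition 2.3 therefore gives
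$$|\nabla^j(g-G)|\le C\ell^{7/2}r^{-2-j}\le C\ell^{1/2}r^{1-j},$$
which is (2).

Finally, for fixed $(z,w)$ the variable $x$ lies in the annulus $|q_\nu|\le|x|\le1$. The volume of $\{r\le s\}$ is thus at most
$$C\int_{|w|\le1}\int_{|z|\le Cs^2}\sum_i\log^+\frac1{|z-z_i(w)|}\le Cs^4|\log s|.\qquad∎$$

## 4. Families of ALE spaces

To close up the examples of Section 3 we need a function $\lambda_0$ which is holomorphic in some places and antiholomorphic in others. The Ricci curvature of $G$ is then bounded as $\ell\to0$, but the bound grows with the number of zeros. In this section we remove that error.

**Condition 4.1.** The locally defined function $\arg\lambda_0$ is harmonic, and its gradient is orthogonal to that of $|\lambda_0|$.

**Proposition 4.2.** *Suppose $\lambda_0:B\to\mathbb C^*$ satisfies Condition 4.1, and let $K\subset B$ be compact. On $\{r\le1\}\subset K\times F$ there are $\mathcal G_0$-invariant metrics $G'$, equal to $G$ for $r\ge\ell^{1/4}$, such that as $\ell\to0$*
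$$\sup|\mathrm{Ric}(G')|\to0,\qquad |\nabla^j(G'-G)|\le C\ell^{1/4}r^{1-j}\quad(j=0,1,2).$$

The linear problem on $F$ has a cokernel. We will overcome it by allowing the quadratically growing trace-free tensor
$$H=V\otimes V+3\,JV\otimes JV-|V|^2g_F .$$
The pairing between quadratic tensors and the cokernel is Biquard's obstruction [3]. The role of $V$ and $e$ is as in Biquard and Hein [4].

On flat $\mathbb C^2$, where $V$ is the position vector, we have $\sum\partial_i^2H=(2+6-8)g=0$ and $\operatorname{div}H=(5-3-2)V=0$. Therefore on $F$
$$PH=O(r^{-4}),\qquad \beta H=O(r^{-3}).\tag{4.1}$$

**Lemma 4.3.** *Let $E=O(r^{-4})$ be a symmetric tensor on $F$, invariant under $\mathcal G_0$ and complex conjugation. Then $Ph=E$ has an invariant solution $h=cH+O(r^{-1})$, with $c\in\mathbb R$, depending linearly and continuously on $E$.*

*Proof.* The operator $P:C^{2,\alpha}_{-1}\to C^{0,\alpha}_{-3}$ is Fredholm, and its image is the $L^2$-orthogonal complement of its decaying kernel [18].

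Elements of this kernel are trace-free by the maximum principle. Trace-free tensors form the bundle $\Lambda^2_-\otimes\Lambda^2_+$. The second factor is trivialised by the hyperkähler forms, and $P$ acts as the Hodge Laplacian on the first. A decaying anti-self-dual form in the kernel of the Laplacian is closed, by integration by parts, and is then $O(r^{-4})$. So by [13] the kernel is $H^2(F,\mathbb R)\otimes\mathbb R^3$.

Each non-trivial character of $\mathbb Z_m$ occurs once in $H^2(F,\mathbb C)$. The characters on the hyperkähler forms are $1,\mu,\mu^{-1}$. Hence the $\mathbb Z_m$-invariant part of the kernel has dimension 2.

It contains $e=\frac12\mathcal L_Vg_F-g_F$, by (2.2), and therefore also $Je$. Conjugation fixes $e$ and changes the sign of $Je$. Thus the only obstruction for an invariant tensor is its pairing with $e$, and it remains to show that $\int\langle PH,e\rangle\ne0$.

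Since $Pe=0$ and $e=O(r^{-4})$, the tensor $e$ is homogeneous of degree $-4$ up to an error $O(r^{-5})$. Also $\langle H,e\rangle=-2e(V,V)$, because $e$ anticommutes with $J$. Let $n$ be the outward normal to a large sphere. Green's formula gives
$$\int_F\langle PH,e\rangle=\lim\oint\big(\langle H,\nabla_ne\rangle-\langle\nabla_nH,e\rangle\big)=\lim\oint\frac{-6}{r}\langle H,e\rangle=12\lim\oint e(V,n).$$
Now $\operatorname{div}(eV)=\langle e,1+e\rangle=|e|^2$. So the pairing equals $12\int_F|e|^2>0$. ∎

*Proof of Proposition 4.2.* The projection to $B$ is a Riemannian submersion for $G$. Write $\log\lambda=a_1+ia_2$, and take orthonormal coordinates on $B$. The horizontal lift of $\partial_i$ is $\partial_i-(\partial_ia_1)V-(\partial_ia_2)JV$. The shape operator of the fibres in this direction is
$$S_i=-(\partial_ia_1)\,e-(\partial_ia_2)\,Je .$$
The curvature of the horizontal distribution is a multiple of $[V,JV]=2JeV=O(r(\zeta)^{-3})$. This curvature and its horizontal derivatives have $G$-norm at most $C\ell$.

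We apply O'Neill's formulae [2, 9.36], regarding Ricci curvature as an endomorphism. The term of order $\ell^{-2}$ vanishes because $F$ is Ricci-flat. The term of order $\ell^{-1}$ vanishes because the $S_i$ are trace-free and divergence-free. What remains is
$$|\mathrm{Ric}(G)-E|\le C\ell,$$
where $E=E^h\oplus E^v$ is independent of $\ell$. Its horizontal part is $E^h_{ij}=-\operatorname{tr}(S_iS_j)$. Its vertical part is minus the horizontal divergence of $S$:
$$E^v=(\Delta a_1)e+(\Delta a_2)Je-|da_1|^2\mathcal L_Ve-|da_2|^2\mathcal L_{JV}(Je)-\langle da_1,da_2\rangle\big(\mathcal L_V(Je)+\mathcal L_{JV}e\big),$$
where $\Delta=\sum\partial_i^2$.

In particular $E=O(r(\zeta)^{-4})$, and $E$ is $\mathcal G_0$-invariant. Condition 4.1 removes the second and last terms of $E^v$. The other three are invariant under conjugation.

Fix $p\in K$. The metrics $|\lambda(p)|^{-2}G$ converge smoothly to the product $\mathbb R^2\times F$. Passing to the limit in the contracted Bianchi identity, we find that $\beta E_p=0$, where $E_p$ is viewed as a translation-invariant tensor on the product.

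We now solve $Ph_p=-2E_p$ on the product. For the vertical part we use Lemma 4.3. For the horizontal part we invert the scalar Laplacian of $F$, which gives a solution that is $O(r(\zeta)^{-1})$. The result is $\mathcal G_0$-invariant and smooth in $p$.

By (2.2) we have $\nabla^*\nabla\beta h_p=0$, and $\beta h_p$ decays by (4.1). So $\beta h_p=0$, and therefore
$$\mathrm{Ric}'_{\mathbb R^2\times F}(h_p)=-E_p .$$

Let $\chi$ be a fixed function of $\log r/\log\ell$ which is $1$ for $r\le\ell^{1/2}$ and $0$ for $r\ge\ell^{1/4}$. Regard $h$ as an endomorphism by means of the horizontal splitting, and set
$$G'=G\big((1+k)\,\cdot\,,\cdot\big),\qquad k=\chi|\lambda|^2h.$$
Then $k=O(r^2)$, which gives the required bound on $G'-G$. The right-hand side of (2.1) is at most $Cr^2$.

To evaluate the linear term at a point with $r\le\ell^{1/4}$, rescale by $r^{-1}$. On a ball of fixed size the following hold, with derivatives:

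- $G$ differs from the product metric by at most $Cr$;
- the bounded tensor $r^{-2}|\lambda|^2h$, with $r$ frozen at the centre, differs from a translation-invariant one by at most $Cr$;
- $\chi$ differs from a constant by at most $C/|\log\ell|$.

It follows that
$$|\mathrm{Ric}(G')|\le(1-\chi)|E|+C\big(\ell^{1/4}+1/|\log\ell|\big).$$
Where $\chi\ne1$ we have $r(\zeta)\ge c\ell^{-1/2}$, so that $|E|\le C\ell^2$. ∎

## 5. Construction of closed manifolds

In this section $m=3$ and $\mu=e^{2\pi i/3}$. We will divide by the element
$$\sigma:(x,y,z)\mapsto(\mu x,\mu^2y,\mu z)$$
of $\mathcal G_0$. It acts freely on $\mathbb C^3\setminus0$. The quotient of the cone $f=0$ by $\sigma$ is the singularity $\frac19(1,2)$. We need a compact Ricci-flat orbifold containing this singularity.

**Example 5.1.** For general constants $c_i$, let $\Sigma\subset\mathbb{CP}^4$ be the surface
$$x_0x_1+x_2x_3=0,\qquad c_0x_0x_2x_4+c_1x_1^3+c_2x_2^3+c_3x_3^3+c_4x_4^3=0 .$$
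This is a degenerate member of a family of K3 surfaces of Artebani and Sarti [1]. It is preserved by $\operatorname{diag}(1,1,\mu^2,\mu,\mu)$.

The cubics have the single base point $p=[1,0,0,0,0]$, and the general one misses the vertex of the quadric. By Bertini's theorem, $\Sigma$ is smooth away from $p$. At $p$ we eliminate $x_1$ and find the leading terms $c_0x_2x_4+c_3x_3^3$. By the equivariant Morse lemma, this germ is $xy+z^3=0$ with the action of $\sigma$.

The only other fixed points are the three points of $\Sigma$ with $x_0=x_1=x_2=0$. So $Q=\Sigma/\mathbb Z_3$ has one point of type $\frac19(1,2)$ and three isolated $\mathbb Z_3$-points. The canonical bundle of $\Sigma$ is trivial, so $Q$ has a Ricci-flat orbifold metric by [15, Thm. 6.5.6].

*Proof of Theorem 1.2.* It is enough to treat $n=6$, since we can multiply by a flat torus.

Fix a flat torus $B$ and a non-constant elliptic function $\wp$ on it. Scale $B$ so that the closed unit discs about the zeros and poles of $\wp$ are embedded and disjoint, with $|\wp|<\frac12$ on the former and $|\wp|>2$ on the latter.

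Let $\epsilon>0$ be small and let $a$ be a positive integer. We will construct $M$ with $|\mathrm{Ric}|\le\epsilon$ and $b^2\ge6a$. Its diameter and volume will be controlled by $B$ and $Q$ alone.

*Step 1: the outer piece.* Use Lemma 2.1 to resolve the three $\mathbb Z_3$-points of $Q$, and to make the metric flat on a ball $\{r\le c\}$ about the remaining point. Call the result $Q'$. It has $|\mathrm{Ric}|\le\epsilon$. We decrease $c$ so that $\{|w|\le c,\ r\le c\}$ lies in the ball of Proposition 3.3.

*Step 2: the inner piece.* Choose a smooth function $b:\mathbb R\to\mathbb R$ with $b(s)=-a|s|$ for $|s|\ge\log2$. Put
$$\lambda_0=e^{b(\log|\wp|)}\,(\wp/|\wp|)^a .$$
Away from the zeros and poles of $\wp$, this satisfies Condition 4.1. It equals $\wp^a$ on the discs about the zeros and $\bar\wp^{-a}$ on the discs about the poles.

On each disc, then, $\lambda_0$ is holomorphic in a suitable isometric coordinate $w$. It vanishes only at the centre, and to order at least $a$. Consider
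$$\{(p,Z)\in B\times\mathbb C^3:\ f(Z)=\lambda(p)^6,\ r\le c\}.$$
Over each disc $|w|\le c$, replace it by the smoothing $f(Z)=\lambda(w)^6-1/\nu$, with $\nu=\nu(\ell)$ large. We obtain a manifold with boundary $W$, on which $\sigma$ acts.

*Step 3: the metric.* On $|w|\le c/2$ we use the metric $g$ of Proposition 3.3. Outside the discs $|w|\le c$ we use the metric $G'$ of Proposition 4.2. In between we use $\chi g+(1-\chi)G'$, for a fixed cut-off function $\chi(|w|)$.

On the transition region both $g-G$ and $G'-G$ satisfy $|\nabla^jk|\le C\ell^{1/4}r^{1-j}$. We also have $|\mathrm{Rm}(G)|\le Cr^{-2}$, $|\nabla\chi|\le C$ and $|\nabla^2\chi|\le Cr^{-1}$. So the quadratic terms in (2.1), and the terms containing derivatives of $\chi$, are all at most $C\ell^{1/4}$. This gives
$$\big|\mathrm{Ric}(\chi g+(1-\chi)G')-\chi\,\mathrm{Ric}(g)-(1-\chi)\mathrm{Ric}(G')\big|\le C\ell^{1/4}.$$

On $\{c/2\le r\le c\}$ the resulting metric converges smoothly and equivariantly to the flat product metric. We cut off so that it is flat near $r=c$. Then $W$ has a $\sigma$-invariant metric whose Ricci curvature tends to zero uniformly as $\ell\to0$. We glue $W/\langle\sigma\rangle$ to $B\times(Q'\setminus\{r<c\})$.

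*Step 4: the Betti number.* The fixed points of $\sigma$ in $W$ are given by $Z=0$ and $\lambda(w)^6=1/\nu$. There are at least $6a$ of them. They are isolated, and the metric is Ricci-flat near them. Resolve them as in Example 2.2 to obtain a closed connected manifold $M$. For small $\ell$ we can arrange that $|\mathrm{Ric}|\le\epsilon$.

Each exceptional $\mathbb{CP}^2$ has a Thom form. This closed 2-form has integral $-3$ over a line in that $\mathbb{CP}^2$, and it vanishes near the others. Hence $b^2(M)\ge6a$.

*Step 5: diameter and volume.* For small $s>0$, let $M_s$ be the complement of the region $r<s$. As $\ell\to0$ it converges to $B\times(Q'\setminus\{r<s\})$. So for small $\ell$ it has diameter at most $D_0$ and volume at least $v$, where $D_0$ and $v$ depend only on $B$ and $Q$.

By Proposition 3.3(3) and the form of $G$, we can make $\operatorname{vol}(M\setminus M_s)$ as small as we like by choosing first $s$ and then $\ell$. Suppose a point $p$ had distance exactly 1 from $M_s$. Then
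$$\operatorname{vol}B_1(p)\le\operatorname{vol}(M\setminus M_s),\qquad \operatorname{vol}B_{D_0+2}(p)\ge v.$$
This contradicts the Bishop–Gromov inequality. Therefore $\operatorname{diam}M\le D_0+2$. ∎

## 6. Resolving $\mathrm{Spin}(7)$-orbifolds

For Theorem 1.3 we need to resolve singularities without losing the exact equations.

**Proposition 6.1.** *Let $(Y,\Omega)$ be a $\mathrm{Spin}(7)$-manifold, not necessarily complete. Let $\tau$ be an involution preserving $\Omega$ whose fixed set is a compact Cayley submanifold $N$. Suppose $N$ has a closed self-dual 2-form $\gamma$ without zeros. Let $U$ be a relatively compact invariant neighbourhood of $N$, and let $M\to U/\langle\tau\rangle$ be the resolution by Eguchi–Hanson spaces determined by $\gamma$.*

*Then for small $t$, $M$ has a torsion-free $\mathrm{Spin}(7)$-structure. As $t\to0$, its metric is uniformly close to the one obtained by gluing in Eguchi–Hanson spaces of size comparable to $t$.*

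Compact versions are due to Joyce and Karigiannis [16] for $G_2$ and to Majewski [19] for $\mathrm{Spin}(7)$. We give a proof because we need the local statement. The nonlinear equation is Joyce's [14], and the linear estimate is a Campanato iteration. Improved estimates of a different kind were obtained by Platt [22].

### 6.1. The linear estimate

**Lemma 6.2.** *Let $E$ be a complete Riemannian manifold. Suppose $d\eta=da$ and $d^*\eta=d^*b$ on a ball $B_R\subset\mathbb R^4\times E$. Then for $0<\vartheta<1$*
$$\int_{B_{\vartheta R}}|\eta|^2\le C\vartheta^4\int_{B_R}|\eta|^2+C\int_{B_R}\big(|a|^2+|b|^2\big),$$
*where $C$ is independent of $E$ and $R$.*

*Proof.* Extend $a$ and $b$ by zero. Subtract from $\eta$ the $L^2$-projection of $a$ to $\overline{\operatorname{im}d^*}$ and that of $b$ to $\overline{\operatorname{im}d}$. This reduces us to the case where $\eta$ is closed and coclosed.

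Let $x$ be the coordinate on $\mathbb R^4$. For any cut-off function $\chi$, the product structure gives
$$\|\nabla_x(\chi\eta)\|_{L^2}\le\|(d+d^*)(\chi\eta)\|_{L^2}=\big\||d\chi|\,\eta\big\|_{L^2}.$$
The $x$-derivatives of $\eta$ are also closed and coclosed, so we may iterate this inequality.

Now apply the Sobolev embedding $H^3(\mathbb R^4)\subset C^0$ for functions with values in $L^2(E)$. It bounds the integral of $|\eta|^2$ over each slice $(\{x\}\times E)\cap B_{R/8}$ by $CR^{-4}\int_{B_R}|\eta|^2$. Integrating in $x$ proves the claim for $\vartheta\le\frac18$, and the other cases are trivial. ∎

**Condition 6.3.** $(\hat M_t,g_t)$ is a family of closed oriented 8-manifolds of bounded diameter, such that:

1. the metrics $t^{-2}g_t$ have uniformly bounded geometry;
2. for each $\delta>0$ there is $R_0>0$ such that, for small $t$, every ball of radius $R_0$ embeds in some product $\mathbb R^4\times E$, with $E$ complete, so that the two metrics differ by at most $\delta$ in $C^0$.

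For a 4-form $\xi$ with coexact part $\xi'$, put $T\xi=\xi'-*\xi'$. Then $T\xi$ is anti-self-dual, $dT\xi=d\xi$, and $\|T\xi\|^2_{L^2}\le2\|\xi\|^2_{L^2}$. Define
$$\|\xi\|=\sup|\xi|+t^{1/2}[\xi]_{1/2}+\sup_{p,\ R\ge t}\Big(t^{-9/2}R^{-7/2}\int_{B_R(p)}|\xi|^2\Big)^{1/2},$$
where the Hölder seminorm is taken over distances at most $ct$.

**Lemma 6.4.** *Under Condition 6.3, $\|T\xi\|\le C\|\xi\|$ with $C$ independent of small $t$.*

*Proof.* Put $\eta=T\xi$, and let $*_0$ be the Hodge star of the product metric in one of the embeddings. Then
$$d\eta=d\xi,\qquad d*_0\eta=d\big((*_0-*)\eta-\xi\big).$$
So Lemma 6.2 applies with $|a|+|b|\le C(|\xi|+\delta|\eta|)$. For $I(R)=R^{-7/2}\int_{B_R(p)}|\eta|^2$ and $t\le R\le R_0$, it gives
$$I(\vartheta R)\le C_0\vartheta^{-7/2}(\vartheta^4+\delta^2)I(R)+C_\vartheta\,t^{9/2}\|\xi\|^2.$$
Choose $\vartheta$ with $2C_0\vartheta^{1/2}\le\frac12$, and then take $\delta=\vartheta^2$.

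For $R\ge\vartheta R_0$, the global $L^2$ estimate and the diameter bound give $I(R)\le Ct^{9/2}\|\xi\|^2$. By iteration the same bound holds for all $R\ge t$. At $R=t$ it says that the mean square of $\eta$ is at most $C\|\xi\|^2$. The interior Schauder estimate for $d+d^*$ at the scale $t$ controls the other two terms of the norm. ∎

### 6.2. The gluing

*Proof of Proposition 6.1.* Along $N$, write $\Omega$ as in (2.3), with $\gamma=\phi^2\gamma_1$ for a positive function $\phi$. The form $\omega_1$ reduces the structure group of the normal bundle to $\mathrm U(2)$.

Let $E$ be the Eguchi–Hanson space. Its hyperkähler forms $\omega_a$ are asymptotic to the flat ones $\omega_a^0$, and $\omega_2,\omega_3$ are exact. Form the associated bundle over $N$ with fibre $E$. We identify its end with the normal bundle modulo $\pm1$ using the scale factor $s=t\phi$. A $\mathrm U(2)$-connection extends equivariant forms on $E$ to the total space. Let $\rho$ be a smooth positive function comparable to $t$ near the exceptional set, and equal to the distance from $N$ on the end.

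Since $H^2_c(E)\cong H^2(E)$, we can write, equivariantly,
$$\omega_1=\varpi+d\alpha_1,\qquad\omega_2=d\alpha_2,\qquad\omega_3=d\alpha_3,\qquad\mathrm{vol}_E=d\alpha_0 .$$
Here $\varpi$ is a multiple of a Thom form of the exceptional sphere. Integrating from infinity, we may arrange that
$$\alpha_a=\tfrac12\iota_{r\partial_r}\omega_a^0+O(r^{-3}),\qquad \alpha_0=\tfrac14\iota_{r\partial_r}\mathrm{vol}^0+O(r^{-3}).$$
For $\alpha_0$ this uses the fact that the volume form of the link is $O(r^{-3})$.

Extend $\varpi$ to the same multiple $\hat\varpi$ of a Thom form of the exceptional set. Define
$$\Psi_{\rm in}=s^2\sum_{a=1}^3\gamma_a\wedge\alpha_a+s^4\alpha_0,\qquad \Phi_{\rm in}=\mathrm{vol}_N+t^2\gamma\wedge\hat\varpi+d\Psi_{\rm in}.$$
The form $\Phi_{\rm in}$ is closed, because $\gamma$ is. The terms involving horizontal derivatives or the curvature of the connection are $O(\rho)$. Hence
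$$\Phi_{\rm in}=\mathrm{vol}_N+s^2\sum\gamma_a\wedge\omega_a+s^4\mathrm{vol}_E+O(\rho),$$
and the leading part is a $\mathrm{Spin}(7)$-structure.

On a tubular neighbourhood of $N$, radial integration gives $\Omega=\mathrm{vol}_N+d\Psi_{\rm out}$, with
$$\Psi_{\rm in}-\Psi_{\rm out}=O(\rho^2+t^4\rho^{-3}).$$
Interpolate between the two primitives on $t^{4/5}\le\rho\le2t^{4/5}$. This gives a closed 4-form $\Phi_t$, equal to $\Omega$ for $\rho\ge2t^{4/5}$.

Write $\Phi_t=\Omega_t+\xi$, where $\Omega_t=\Theta(\Phi_t)$. Then $\xi$ is supported in $\rho\le2t^{4/5}$, and $|\nabla^j\xi|\le Ct^{4/5}\rho^{-j}$. A ball of radius $R$ meets the support in a set of volume at most $CR^4t^{16/5}$. Therefore
$$\int_{B_R}|\xi|^2\le Ct^{24/5}R^4,\qquad\text{and so}\qquad\|\xi\|\le Ct^{3/20}.$$

Choose a compact invariant domain with smooth boundary containing $\bar U$ in its interior. Let $\hat M_t$ be the double of its resolution, with the metric of $\Omega_t$ smoothed near the seam independently of $t$. Condition 6.3 holds. Near the exceptional sets we use a local trivialisation, with the Eguchi–Hanson fibre over the centre of the ball as the second factor. Elsewhere we use Euclidean charts.

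Let $\chi$ be a fixed cut-off function which is $1$ on $M$ and is supported in the first half, away from the seam. We have
$$\|\chi\mathcal R(\eta)-\chi\mathcal R(\eta')\|\le C(\|\eta\|+\|\eta'\|)\|\eta-\eta'\|.$$
By Lemma 6.4 and the contraction principle, the equation
$$\eta=T\big(\xi-\chi\mathcal R(\eta)\big)$$
has a solution with $\|\eta\|\le Ct^{3/20}$. On $M$ it satisfies
$$d\big(\Omega_t+\eta+\mathcal R(\eta)\big)=d\Phi_t=0.$$
This system is elliptic for small anti-self-dual $\eta$, so $\eta$ is smooth. Thus $\Omega_t+\eta+\mathcal R(\eta)$ is the required structure. ∎

## 7. Antiholomorphic involutions

Now take $m=4$, and consider the involution
$$\tau:(x,y,z,w)\mapsto(\bar y,\bar x,\bar z,\bar w).$$
If $q$ has real coefficients, the fixed set of $\tau$ on $xy+q=0$ is
$$\{(x,z,w)\in\mathbb C\times\mathbb R^2:\ |x|^2=-q(z,w)\}.$$
An annular component of $\{q\le0\}\subset\mathbb R^2$ therefore gives a component $L\cong S^2\times S^1$ of the fixed set. The circle in $\mathcal G_0$ rotates $x$, and the exchange of $x$ and $y$ acts on $L$ as $x\mapsto\bar x$. Together they generate an action of $\mathrm O(2)$.

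**Example 7.1.** Fix $j\ge1$ and put $a=j+1$. Let
$$p(w)=A\prod_{i=1}^j(w-i)^2,\qquad q=(z^2+p-1)(z^2+p-2).$$
For large $A$, zero is a regular value of $q$ on $\mathbb R^2$, and $\{q\le0\}$ consists of $j$ annuli. With $\delta=1/\nu$, define
$$q_\nu(z,w)=\delta^{4a}q(z/\delta^a,w/\delta)+\ell^8w^{8a}+\epsilon_\nu .$$
Here $\epsilon_\nu\in(0,\delta^{4a+1})$ is chosen so that the complex curve $q_\nu=0$ is nonsingular.

Since $\deg p<2a$, we have $q_\nu\to z^4+\ell^8w^{8a}$. So this is a smoothing of $X_\ell$ for $\lambda_0=e^{\pi i/8}w^a$.

In the rescaled real variables, $\delta^{-4a}q_\nu$ is $q$ plus a positive function which tends to zero smoothly on compact sets. Hence, for large $\nu$, the fixed set of $\tau$ consists of exactly $j$ copies of $S^2\times S^1$. They converge to the origin of $\mathbb C^4$.

Harmonic forms without zeros on real loci are also studied by Chiu, Platt and Spicer [7]. In our case they come from symmetry.

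**Lemma 7.2.** *For any $\mathrm O(2)$-invariant metric on $L$, a non-zero harmonic 1-form $\alpha$ has no zeros.*

*Proof.* The group acts trivially on $H^1(L,\mathbb R)$, so $\alpha$ is invariant. Its value on the rotation field is constant by Cartan's formula, and is therefore zero, since the field has zeros.

The fixed set of the reflection is the double of the annulus. This is a torus $T$ meeting every orbit. Along $T$ the normal component of $\alpha$ vanishes, so it is enough to show that $\alpha|_T$ has no zeros.

Near a zero write $\alpha=du$, with $u$ vanishing at the point. By unique continuation, the leading Taylor term of $u$ is a non-zero harmonic polynomial on $\mathbb R^3$ of some degree $d\ge2$.

Away from the axes of rotation, this polynomial is independent of the direction normal to $T$. On an axis it is a zonal harmonic. In both cases its restriction to the tangent plane of $T$ is a product of $d$ distinct real linear factors.

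So each zero of $\alpha|_T$ is isolated, with index $1-d<0$. Since $\chi(T)=0$, there are none. ∎

*Proof of Theorem 1.3.* Fix $j$. Apply Proposition 3.3 to Example 7.1, with $\Gamma$ generated by $\tau$ and $\mathrm O(2)$, and call the result $X$. Put $X_{(s)}=\{|w|\le s,\ r\le s\}$. Fix $c>0$, independent of $j$, such that $X_{(c)}$ is a compact subset of $X$.

We first show that $X_{(s)}$ has small diameter when $s$, and then $\ell$, are small. Parts (1) and (2) of Proposition 3.3 give three facts:

- any path from $X_{(c/2)}$ to $\partial X_{(c)}$ has length at least $c/3$;
- the set $\partial X_{(s)}$ has diameter at most $Cs$;
- a ball of radius $c/4$, centred within $c/12$ of $\partial X_{(s)}$, has volume at least a constant $v_0>0$ independent of $j$.

Suppose $p\in X_{(s)}$ has distance $d\le c/12$ from $\partial X_{(s)}$. The Bishop–Gromov inequality and part (3) give
$$v_0(4d/c)^6\le\operatorname{vol}B_d(p)\le Cs^4|\log s|.$$
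Every component of $X_{(s)}$ meets its boundary, because $X$ has no compact components. By continuity of the distance, all of $X_{(s)}$ is therefore close to $\partial X_{(s)}$, as claimed. For large $\nu$ the fixed components $L_1,\dots,L_j$ lie in $X_{(s)}$.

Let $Y=X\times\mathbb C/\mathbb Z$, with coordinate $v_1+iv_2$ on the second factor. Extend $\tau$ by complex conjugation, and choose the phase of the holomorphic volume form so that $\tau^*\theta=\bar\theta$. Then $\tau$ preserves $\Omega=\frac12\omega^2+\operatorname{Re}\theta$. Its fixed set is
$$N=\bigsqcup_{i=1}^jL_i\times S^1,$$
which is special Lagrangian and hence Cayley. On each component, the self-dual part of $dv_1\wedge\alpha$ is harmonic. It has no zeros, by Lemma 7.2.

Apply Proposition 6.1 with $U$ the interior of $X_{(c)}\times\{|v_2|\le c\}$ and with $t$ small. We obtain a $\mathrm{Spin}(7)$-manifold $M_j$ containing $j$ disjoint compact oriented exceptional 6-manifolds.

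In each of these choose an exceptional sphere over a point with $v_1=0$. The intersection matrix of the spheres with the 6-manifolds is $-2$ times the identity. So the spheres are linearly independent in $H_2(M_j,\mathbb R)$.

Let $p_j$ lie on one of them. Choose $s$, $\ell$ and $t$ small, in that order. Then all the spheres lie in as small a ball about $p_j$ as we wish. The ball $B_{c/4}(p_j)$ has compact closure, and its volume is bounded below independently of $j$ by Proposition 3.3(1). Rescaling lengths by $4/c$ completes the proof. ∎

## 8. Results and further work

Theorem 1.2 answers Question 1.1 in the negative for every $n\ge6$. The answer is positive for $n\le4$ by [6], so only dimension 5 remains. Our construction needs a two-dimensional singular set with a four-dimensional normal cone, and does not reach that case.

The closed manifolds of Theorem 1.2 are not Einstein, and the Ricci-flat manifolds of Theorem 1.3 are not complete. We do not claim that the holonomy of the latter is the whole of $\mathrm{Spin}(7)$. In particular, we have not decided whether $b^2$ is bounded for compact manifolds with holonomy $\mathrm{Spin}(7)$, or for closed noncollapsed Einstein manifolds.

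The two theorems do restrict what a proof of such a bound could look like. By Theorem 1.2 it could not be stable under small perturbations of the Ricci tensor. By Theorem 1.3 it could not come from a bound on the homology carried by small balls.
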